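\documentclass[12pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fu}{\mathfrak{u}}

\begin{document}

\title{Counting loxodromics in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

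\begin{abstract}
Let $\Gamma$ be a finitely generated group of matrices with algebraic entries whose Zariski closure is connected and semisimple, for instance $\SL_d(\Z)$ for any $d\ge 2$. We prove that loxodromic elements are generic in every Cayley graph of $\Gamma$, and that the translation length of a random element of the ball of radius $n$ tends to infinity in probability. This follows from a structure theorem: a subvariety which contains a definite proportion of a large ball must contain a coset of a horospherical subgroup extended by a torus. The proof needs neither an automatic structure, nor a contracting element, nor precise asymptotics for the size of balls. We give applications to higher rank lattices, to commuting probabilities, and to the density of amenable and reductive subgroups.
\end{abstract}

\maketitle

\section{Introduction}

Gekhtman, Taylor and Tiozzo \cite{GTT} proved that when a hyperbolic group acts nonelementarily on a hyperbolic space, almost all elements of a large ball in any Cayley graph are loxodromic. They were motivated by Farb's conjecture that pseudo-Anosov mapping classes are generic \cite{Farb}. That conjecture is now a theorem of Choi \cite{Choi1}, and the corresponding statement is known for all acylindrically hyperbolic groups \cite{Choi2,DY}. These results rest on negative curvature along some direction in the group. They do not apply to $\SL_d(\Z)$ for $d\ge3$, or to any other irreducible lattice of higher rank.

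In this paper we count loxodromics in such groups, with no restriction on the rank or on the generating set.

Throughout, $K\subset\C$ is a number field and $\Gamma\le \SL_d(K)$ is a finitely generated group whose Zariski closure $G$ is connected, semisimple and nontrivial. We fix an arbitrary finite symmetric generating set, and write $|g|$ for word length and $B_n$, $S_n$ for the ball and sphere of radius $n$. A subset $A\subset \Gamma$ is \emph{generic} if $\#(A\cap B_n)/\#B_n\to1$.

Let $\V$ be a finite set of places of $K$, containing the archimedean ones, outside of which the entries of $\Gamma$ are integral. Then $\Gamma$ acts properly on the product $X$ of the symmetric spaces and Bruhat--Tits buildings of the groups $G(K_v)$, $v\in\V$. An element $g$ is \emph{loxodromic} if its translation length
\[
\tau_X(g)=\lim_{m\to\infty}\frac{d_X(x,g^mx)}{m}
\]
is positive. For $\Gamma=\SL_d(\Z)$ we have $X=\SL_d(\R)/\mathrm{SO}(d)$, and $\tau_X(g)$ is comparable to the logarithm of the spectral radius of $g$.

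Our main theorem is the following.

\begin{theorem}[Genericity of loxodromics]\label{th:lox}
For every finite generating set of $\Gamma$ and every $L\ge0$,
\[
\frac{\#\{g\in B_n:\tau_X(g)>L\}}{\#B_n}\to1
\]
as $n\to\infty$. In particular, loxodromics are generic in $\Gamma$.
\end{theorem}

The same holds for counting in spheres, by Lemma \ref{lem:growth}. The non-loxodromic elements can be plentiful. In $\SL_d(\Z)$ with $d\geq 3$, unipotent elements are exponentially distorted \cite{LMR}, so even a cyclic unipotent subgroup meets $B_n$ in exponentially many points.

\subsection{Subvarieties of positive density}

We deduce Theorem \ref{th:lox} from a general restriction on the algebraic conditions that a positive proportion of a ball can satisfy.

\begin{definition}\label{def:wide}
A closed subgroup $H\le G(\C)$ is \emph{wide} if there is a proper parabolic subgroup of $G$ such that $H$ contains its unipotent radical and a nontrivial torus in the center of one of its Levi subgroups. A subgroup of $\Gamma$ is \emph{wide} if its Zariski closure is.
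\end{definition}

\begin{theorem}[Structure of dense subvarieties]\label{th:structure}
For every $D\ge1$ and $\epsilon>0$ there is $n_0$ with the following property. Let $V\subset G(\C)$ be defined by polynomials of degree at most $D$ in the matrix entries, and suppose that
\[
\#(V\cap B_n)\ge\epsilon\,\#B_n
\]
for some $n\ge n_0$. Then $V$ contains a coset $\overline{H}x$, where $x\in\Gamma$ and $\overline H$ is the Zariski closure of a wide subgroup $H\le\Gamma$.
\end{theorem}

Proper subvarieties of positive density do exist. If $F_2\times F_3\le\SL_2(\Z)\times\SL_2(\Z)$ is given its standard generators, then the wide subgroup $\{1\}\times F_3$ has positive density. This example also shows that generic elements need not be loxodromic on each factor of $X$.

The bound $n_0$ does not depend on the coefficients of the equations. We will see that the characteristic polynomial is never constant on a coset of a wide subgroup, which gives the next statement.

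\begin{theorem}[Characteristic polynomials]\label{th:char}
As $n\to\infty$,
\[
\max_{p\in K[t]}\ \frac{\#\{g\in B_n:\det(t-g)=p(t)\}}{\#B_n}\to0 .
\]
\end{theorem}

For a fixed subgroup we obtain a quantitative conclusion.

\begin{theorem}[Density of subgroups]\label{th:sum}
If $H\le\Gamma$ is not wide, then
\[
\sum_{n\ge0}\frac{\#(H\cap B_n)}{\#B_n}<\infty .
\]
\end{theorem}

These results fall short of the hyperbolic picture in two respects. We prove neither a rate of convergence in Theorem \ref{th:lox} nor linear growth of translation length. Also, the stabilizer of a vector in $\SL_d$ is wide when $d\geq3$, so Theorem \ref{th:structure} does not show that a generic element of $\SL_d(\Z)$ has irreducible characteristic polynomial.

\subsection{Methods and connections to previous results}

Two other models of a random element of a linear group are well understood. Lattice points in norm balls are counted in \cite{DRS,EM}. For random walks, Rivin \cite{Rivin} proved that the characteristic polynomial is generically irreducible in $\SL_d(\Z)$, and Lubotzky--Meiri \cite{LM} showed that virtually unipotent elements are exponentially rare. Aoun \cite{Aoun} and Becker--Breuillard \cite{BB} proved that random walks escape subvarieties. These results do not transfer to word balls, whose uniform measure can differ from both models by exponential factors.

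The results on word balls mentioned above use a geodesic automaton \cite{GTT} or a contracting element for some action \cite{Yang,Choi1,Choi2,DY}. We replace these by a cut-and-paste argument with three steps.

First, we show that a product $\gamma f q$, where $f$ is suitably chosen from a finite set, determines $\gamma$ and $q$ up to bounded ambiguity once the coset $Hq$ is known, provided that $H$ is not wide. In rank one, the point where two aligned segments meet lies near a geodesic. In higher rank it is only known to lie near a flat, in which it could slide. A vector defining $H$ gives a convex function on this flat, and we arrange for that function to have a vertex at the meeting point.

Second, given a dense subset of $B_n$, we remove $j$ letters from the right end of its elements and attach new prefixes of length at most $j$ on the left. The unknown number of words of length $j$ cancels from the resulting estimate. A pigeonhole argument lets us take all the removed suffixes from one coset at no cost. This produces a second dense subset of a slightly larger ball.

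Third, the product formula shows that the subsets obtained from very different values of $j$ are disjoint. A ball cannot hold arbitrarily many of them.

Several ingredients are borrowed. The use of a finite set to put flags in general position is due to Abels--Margulis--Soifer \cite{AMS}, and was applied to Cartan projections of products by Benoist \cite{Benoist} and Quint \cite{Quint}. Lemma \ref{lem:diamond} is an algebraic form of a familiar property of the diamonds of Kapovich--Leeb--Porti \cite{KLP}. Passing to a minimal subvariety of positive mass goes back to Furstenberg \cite{Furst}. Inserting a fixed element in order to gain growth is an idea of Dal'bo--Otal--Peign\'e \cite{DOP}, and it is also central to \cite{Yang,Choi2,DY}.

\subsection{Applications}

\subsubsection{Lattices}

\begin{corollary}
Let $\Gamma$ be an irreducible lattice in a connected, center-free semisimple Lie group of real rank at least two without compact factors. For every finite generating set and every $L$, the elements of translation length greater than $L$ on the symmetric space are generic in $\Gamma$.
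\end{corollary}

\begin{proof}
By the arithmeticity theorem \cite{Margulis}, $\Gamma$ is a finitely generated Zariski dense subgroup of the $K$--points of an adjoint simple group, and it has bounded orbits on every factor of $X$ outside the given symmetric space. Apply Theorem \ref{th:lox}.
\end{proof}

Theorem \ref{th:lox} applies directly to $\SL_d(\Z)$, to $\mathrm{Sp}_{2g}(\Z)$, and to their thin subgroups. For instance, the automorphism of the $d$--torus defined by a generic element of $\SL_d(\Z)$ has topological entropy larger than any given constant.

\subsubsection{Commuting probability}

Antol\'in, Martino and Ventura \cite{AMV} conjectured that two random elements of a large ball commute with probability tending to zero unless the group is virtually abelian.

\begin{corollary}
If $G$ is absolutely almost simple, then for every finite generating set of $\Gamma$,
\[
\frac{\#\{(g,h)\in B_n\times B_n: gh=hg\}}{(\#B_n)^2}\to0 .
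\]
\end{corollary}

\begin{proof}
If $g$ is loxodromic, its semisimple part is not central, so the centralizer of $g$ lies in a proper reductive subgroup. By Lemma \ref{lem:notwide} it contains no coset of a wide subgroup. Centralizers are defined by linear equations, so by Theorem \ref{th:structure} their density in $B_n$ tends to zero uniformly over loxodromic $g$. Now use Theorem \ref{th:lox}.
\end{proof}

\subsubsection{Subgroups of $\SL_d(\Z)$}

\begin{corollary}
Let $\Gamma\le\SL_d(\Z)$ be finitely generated and Zariski dense in $\SL_d$. Let $H\le\Gamma$ be amenable, or contained in a proper reductive subgroup of $\SL_d$. Then $\sum_n\#(H\cap B_n)/\#B_n<\infty$ for every finite generating set of $\Gamma$.
\end{corollary}

\begin{proof}
Amenable subgroups are virtually solvable \cite{Tits}. Combine Lemma \ref{lem:notwide} with Theorem \ref{th:sum}.
\end{proof}

This covers, for example, $\mathrm{Sp}_{2g}(\Z)$ inside $\SL_{2g}(\Z)$ for $g\geq 2$.

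\subsection{Summary of paper}

Section \ref{sec:wide} collects the algebraic facts about wide subgroups. Section \ref{sec:cartan} recalls Cartan projections and compares two aligned factorizations of one element. In Section \ref{sec:join} we construct the joining operation and prove Theorem \ref{th:sum}. Section \ref{sec:count} contains the main counting argument. Theorems \ref{th:structure}, \ref{th:char} and \ref{th:lox} are deduced from it in Section \ref{sec:generic}.

\section{Wide subgroups}\label{sec:wide}

Theorems \ref{th:structure}, \ref{th:char} and \ref{th:sum} are unaffected by enlarging $K$. Until the proof of Theorem \ref{th:lox} we therefore assume that $G$ is split over $K$ and that $K$ has no real place. For background on algebraic groups see \cite{Borel}.

Fix a split maximal torus $T$ and opposite Borel subgroups $TU$ and $TU^-$. For a set $\theta$ of simple roots, let $P_\theta=L_\theta U_\theta$ be the standard parabolic subgroup whose Levi factor has as simple roots those outside $\theta$. Let $P_\theta^-=L_\theta U_\theta^-$ be its opposite. Say that a dominant weight $\omega$ has \emph{support} $\theta$ if $\langle\omega,\alpha^\vee\rangle\neq0$ exactly for the simple roots $\alpha\in\theta$. In that case $P_\theta$ is the stabilizer of the highest weight line in the irreducible representation of highest weight $\omega$. Every other weight of that representation is $\omega$ minus a sum of simple roots, at least one of which lies in $\theta$.

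In these terms, $H$ is wide exactly when some conjugate of $H$ contains $U_\theta$ and the image of a nontrivial cocharacter $\lambda$ of the center of $L_\theta$, for some nonempty $\theta$. For $H$ defined over $K$, and for each $\theta$ and $\lambda$, this asks for a solution of a system of polynomial equations over $K$. So it can be tested over any algebraically closed field containing $K$. Every simple factor of $G$ is wide, and so is every closed subgroup containing a wide one.

\subsection{Weights along unipotent orbits}

For a vector $w$ in a rational representation of $G$, write $w_\chi$ for its component of $T$--weight $\chi$, and set
\[
\Sigma(w)=\{\chi:(nw)_\chi\ne0\text{ for some }n\in U\}.
\]
Since $U$ is irreducible, the set of $n\in U$ with $(nw)_\chi\ne0$ for all $\chi\in\Sigma(w)$ is Zariski open and nonempty.

\begin{lemma}\label{lem:weights}
Let $w\neq0$ be a vector in a rational representation $W$ of $G$, over a field containing $K$.
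\begin{enumerate}
\item If the stabilizer of the line through $w$ is not wide, then the differences of elements of $\Sigma(w)$ span $X^*(T)\otimes\R$.
\item If a simple factor $G_i$ of $G$ has no nonzero fixed vector in $W$, then $\Sigma(w)$ contains a dominant weight which is nontrivial on $G_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $H$ be the stabilizer. If the differences do not span, there is a nontrivial cocharacter $\lambda$ of $T$ with $\langle\chi,\lambda\rangle$ constant on $\Sigma(w)$. Then $\lambda$ preserves the line through $nw$ for every $n\in U$, so $H$ contains all $U$--conjugates of the image of $\lambda$. Its Lie algebra therefore contains the span $\mathfrak i$ of $\Ad(U)Y$, where $Y=d\lambda(1)$. This span is stable under $T$ and $U$.

Let $\theta\neq\emptyset$ be the set of simple roots $\alpha$ with $\langle\alpha,\lambda\rangle\ne0$, so that $\lambda$ is central in $L_\theta$. For $\alpha\in\theta$ we have $\fg_\alpha=[\fg_\alpha,Y]\subset\mathfrak i$. Thus $\mathfrak i\cap\fu$ is a $T$--stable ideal of $\fu$, and the quotient of $\fu$ by it is generated by the simple root spaces outside $\theta$. Hence $\mathfrak i$ contains the Lie algebra of $U_\theta$, and $H$ is wide.

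(2) The span of $Uw$ contains a nonzero $U$--fixed vector. Any nonzero weight component of it is a highest weight vector whose weight lies in $\Sigma(w)$. That weight is nontrivial on $G_i$, since otherwise the component would be fixed by $G_i$.
\end{proof}

\subsection{Cosets and examples}

\begin{lemma}\label{lem:charpoly}
If $H$ is wide and $g\in G(\C)$, then the characteristic polynomial is not constant on $Hg$.
\end{lemma}

\begin{proof}
After conjugating $H$ and $g$, we may assume that $H$ contains $U_\theta$ and a nontrivial cocharacter $\lambda$ of the center of $L_\theta$. Suppose that the characteristic polynomial is constant on $Hg$. Then the semisimple parts of elements of $Hg$ are conjugate into a finite subset of $T$. So in any representation of $G$, the elements of $Hg$ have only finitely many eigenvalues in total.

The dominant weights with support $\theta$ span $X^*(L_\theta)\otimes\R$, so one of them, $\omega$, satisfies $\langle\omega,\lambda\rangle\neq0$. Let $W$ be the irreducible representation whose dual has highest weight $\omega$. Let $\phi\in W^*$ be a highest weight vector and $e\in W$ a lowest weight vector. Then $\phi$ is $U_\theta$--invariant, $\phi(e)\neq0$, and $P^-_\theta$ preserves the line $\C e$.

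The set of $y\in G$ such that both $y$ and $gy$ lie in $U_\theta P_\theta^-$ is Zariski open and dense. For such $y$, the lines through $ye$ and $gye$ lie in the same $U_\theta$--orbit. So $ug\cdot ye=c\cdot ye$ for some $u\in U_\theta$ and some scalar $c$. Applying $\phi$ gives
\[
c=\frac{\phi(gye)}{\phi(ye)} .
\]
As $c$ is an eigenvalue of $ug\in Hg$, this function of $y$ takes finitely many values, and is therefore constant. The vectors $ye$ span $W$, so $\phi\circ g=c\,\phi$.

It follows that $\phi\circ(\lambda(s)g)=c\,s^{-\langle\omega,\lambda\rangle}\phi$ for all $s\in\C^\times$. This gives infinitely many eigenvalues on $Hg$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:notwide}
\begin{enumerate}
\item If $G$ is absolutely almost simple, then no proper reductive subgroup of $G$ is wide.
\item If $G=\SL_d$, then no virtually solvable subgroup of $\SL_d(\Z)$ has wide Zariski closure.
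\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that $H$ is reductive and contains $U_\theta$ with $\theta\neq\emptyset$. The Killing form of $\fg$ is nondegenerate on the Lie algebra $\fh$, so $\fg=\fh\oplus\fh^\perp$, and $\fh^\perp\subset\fu_\theta^\perp=\mathfrak p_\theta$. The subalgebra generated by $\fh^\perp$ is normalized by $\fh$ and by $\fh^\perp$, so it is an ideal. It lies in $\mathfrak p_\theta\ne\fg$, so it is zero and $H=G$.

(2) Let $H$ be the identity component of the closure, a solvable group defined over $\Q$, and suppose that it is wide. Let $Y$ be a proper nonzero member of the flag defining the relevant parabolic subgroup. Then $H$ contains $1+\mathrm{Hom}(\C^d/Y,Y)$, so every $H$--invariant subspace contains $Y$ or is contained in $Y$. By the Lie--Kolchin theorem there is an invariant subspace of dimension $\dim Y$. Hence $Y$ is invariant, and is the only invariant subspace of its dimension. In particular it is defined over $\Q$.

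Elements of $H\cap\SL_d(\Z)$ therefore have determinant $\pm1$ on $Y$. They are Zariski dense in the connected group $H$, so $H$ has determinant $1$ on $Y$. This holds for every member of the flag, so $H$ contains no nontrivial torus in the center of a Levi subgroup. This is a contradiction.
\end{proof}

\section{Cartan projections and aligned products}\label{sec:cartan}

From now on $C$ denotes a positive constant which may change from line to line. It may depend on the fixed data, but not on the group elements or radii under consideration. A subset of a locally compact group is \emph{bounded} if it is relatively compact.

\subsection{Growth of balls}

\begin{lemma}\label{lem:growth}
There is $\beta>1$ such that $\#B_{n+1}\ge\beta\,\#B_n$ for all $n\geq 0$. In particular $\#S_n\ge(1-\beta^{-1})\#B_n$.
\end{lemma}

\begin{proof}
By the Tits alternative \cite{Tits}, $\Gamma$ is not amenable. The inequality is the failure of F\o lner's condition, applied to $B_n$.
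\end{proof}

\subsection{Cartan projections}

The group $\Gamma$ is discrete in $G_\V=\prod_{v\in\V}G(K_v)$. Let $|\cdot|_v$ extend the usual absolute value of $\Q_v$, and let $d_v=[K_v:\Q_v]$. Put $\fa=X_*(T)\otimes\R$, with positive chamber $\fa^+$ and a Euclidean norm invariant under the Weyl group. Define $\log\colon T(K_v)\to\fa$ by $\chi(\log t)=\log|\chi(t)|_v$. This is a proper homomorphism. Let $T^+\subset\prod_vT(K_v)$ be the set of elements whose logarithm lies in $\fa^+$ at every place.

The Cartan decomposition provides a compact subgroup $\K\le G_\V$ with $G_\V=\K T^+\K$. For $g\in\K t\K$ with $t\in T^+$, we set $\kappa(g)=\log t\in\prod_v\fa^+$. If $\rho$ is irreducible of highest weight $\omega$, then
\begin{equation}\label{eq:norm}
\log\|\rho(g)\|_v=\omega(\kappa(g)_v)+O(1).
\end{equation}
See \cite{Benoist,BQ} for these facts.

The space $\fa$ is a direct sum over the simple factors of $G$. For a set $J$ of simple factors, let $\kappa^J(g)$ be the projection of $\kappa(g)$ to the corresponding summands. We will use the following consequences of \eqref{eq:norm}.

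\begin{enumerate}
\item[(C1)] Multiplying $g$ on either side by elements of a bounded set changes $\kappa(g)$ by a bounded amount.
\item[(C2)] We have $\|\kappa^J(g^{-1}h)\|\le C(1+\|\kappa^J(g)\|+\|\kappa^J(h)\|)$. For $g\in\Gamma$ we have $\|\kappa(g)\|\le C(1+|g|)$.
\item[(C3)] At most $Ce^{CR}$ elements $g\in\Gamma$ satisfy $\|\kappa(g)\|\le R$.
\end{enumerate}

For (C3), note that the entries of such a $g$ are $\V$--integers of size at most $Ce^{CR}$ at each $v\in\V$, and that the $\V$--integers form a lattice in $\prod_vK_v$.

We will also use repeatedly that the maps $n\mapsto t^{-1}nt$ on $U$ and $n\mapsto tnt^{-1}$ on $U^-$ send bounded sets to bounded sets, uniformly in $t\in T^+$.

\subsection{Aligned products}

\begin{lemma}\label{lem:between}
Let $x\in G_\V$ and $t,t'\in T^+$. If $x$ and $(tt')^{-1}x(tt')$ range over bounded sets, then so does $t^{-1}xt$.
\end{lemma}

\begin{proof}
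We may work at a single place. Consider sequences $x_m,t_m,t'_m$ as in the hypothesis, and put $s_m=t_mt_m'$. It suffices to show that $t_m^{-1}x_mt_m$ is bounded along a subsequence. So assume that $x_m\to x$, and that there is a set $\theta$ of simple roots such that $|\alpha(s_m)|\to\infty$ for $\alpha\in\theta$, while $|\alpha(s_m)|$ is bounded for the other simple roots.

Let $e$ be a highest weight vector whose weight $\omega$ has support $\theta$. For a weight $\chi\ne\omega$, the $\chi$--component of $s_m^{-1}x_ms_me$ is $(\omega-\chi)(s_m)\,(x_me)_\chi$. It is bounded, and the scalar factor tends to infinity. Hence $(xe)_\chi=0$, and $x\in P_\theta$.

For large $m$ we can therefore write $x_m=n_mp_m$, with $n_m\in U_\theta^-$ and $p_m\in P_\theta$ both bounded. The simple roots outside $\theta$ are bounded above and below on $s_m$, and hence on $t_m$. So $s_m$ and $t_m$ lie within bounded distance of the center of $L_\theta$. It follows that $s_m^{-1}p_ms_m$ and $t_m^{-1}p_mt_m$ are bounded. Consequently $s_m^{-1}n_ms_m$ is bounded, and so is
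\[
t_m^{-1}n_mt_m=t'_m\,(s_m^{-1}n_ms_m)\,t_m'^{-1}.
\]
Thus $t_m^{-1}x_mt_m$ is bounded.
\end{proof}

Let $\Omega\subset G_\V$ be bounded. We say that a pair $(p,q)$ is \emph{$\Omega$--aligned with data $(u,t)$} if
\[
p=x\,t\,u^{-1},\qquad q=u\,t'\,y
\]
for some $u,x,y\in\Omega$ and $t,t'\in T^+$. The next lemma says that two aligned factorizations of the same element differ by a move along a flat.

\begin{lemma}\label{lem:diamond}
For every bounded $\Omega$ there is a bounded $\Omega'$ with the following property. If $(p_1,q_1)$ and $(p_2,q_2)$ are $\Omega$--aligned with data $(u_1,t_1)$ and $(u_2,t_2)$, and $p_1q_1=p_2q_2$, then
\[
p_1^{-1}p_2\in u_1\,t_1^{-1}t_2\,\Omega' .
\]
\end{lemma}

\begin{proof}
Put $s_i=t_it_i'$, so that $x_1s_1y_1=x_2s_2y_2$. By (C1), $s_2^{-1}s_1$ is bounded. Let $x=x_1^{-1}x_2$. Both $x$ and $s_2^{-1}xs_2=s_2^{-1}s_1y_1y_2^{-1}$ are bounded, so $t_2^{-1}xt_2$ is bounded by Lemma \ref{lem:between}. Finally,
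\[
p_1^{-1}p_2=u_1t_1^{-1}t_2\cdot(t_2^{-1}xt_2)\,u_2^{-1}.\qedhere
\]
\end{proof}

\section{Joining elements along a subgroup}\label{sec:join}

For a subgroup $H\le\Gamma$, let $J(H)$ be the set of simple factors of $G$ in whose adjoint group $H$ has infinite image. We now construct the operation on which the counting is based.

\begin{proposition}\label{prop:join}
Let $H\le\Gamma$ be a subgroup which is not wide, and let $J=J(H)$. There are a finite set $F\subset\Gamma$, a map $f\colon\Gamma\times\Gamma\to F$ and a constant $C_0$ such that the operation
\[
\gamma*q=\gamma\,f(\gamma,q)\,q
\]
has the following properties.
\begin{enumerate}
\item For every $z\in\Gamma$ and every coset $Hq_0$, at most $C_0$ pairs $(\gamma,q)$ satisfy $\gamma*q=z$ and $q\in Hq_0$.
\item If $\gamma_1*q_1=\gamma_2*q_2$ and $q_1q_2^{-1}$ normalizes $H$, then
\[
\|\kappa^J(\gamma_1)\|\le C_0\,(1+\|\kappa(\gamma_2)\|).
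\]
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: test vectors.} By Chevalley's theorem there is a $K$--rational vector $w$, in some representation, whose line has stabilizer exactly $\overline H$.

Let $M$ be the normalizer of $\overline H$ in $G$, and let $G_i\in J$. We claim that $G_i\not\subset M$. Otherwise $[G_i,\overline H^\circ]$ would be a connected normal subgroup of $G_i$ contained in $\overline H$. It is nontrivial by the definition of $J$, so it would equal $G_i$, and $H$ would be wide.

Take a $K$--rational vector whose line has stabilizer $M$. Project it to the $G$--invariant complement of the space of $G_i$--fixed vectors. By the claim the projection $w_i$ is nonzero. So $M$ preserves the line through $w_i$, and $w_i$ lies in a representation with no nonzero $G_i$--fixed vector.

\emph{Step 2: the choice of $f$.} Fix $(l,k')\in\K\times\K$. Consider the following conditions on $f\in\Gamma$, imposed at each $v\in\V$:
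\begin{enumerate}
\item[(a)] $lfk'=n^-a\,n^+$ with $n^-\in U^-$, $a\in T$ and $n^+\in U$;
\item[(b)] $(n^+k'^{-1}w)_\chi\ne0$ for all $\chi\in\Sigma(k'^{-1}w)$, and likewise for each $w_i$.
\end{enumerate}
At each place these define a nonempty Zariski open subset of $G$ over $K_v$. The $K$--points of a proper closed subset over $K_v$ lie in a proper closed subset over $K$, as one sees by expanding an equation in a $K$--basis of $K_v$. Since $\Gamma$ is Zariski dense and $G$ is irreducible, some $f\in\Gamma$ satisfies (a) and (b) at all places.

For this $f$, condition (a) and the nonvanishing of the same components persist in a neighborhood of $(l,k')$. So we may cover $\K\times\K$ by finitely many compact neighborhoods, which we call \emph{types}. By Lemma \ref{lem:weights}, each type comes with
\begin{itemize}
\item an element $f\in\Gamma$;
\item for each $v$, a set $\Sigma_v$ of weights whose differences span $X^*(T)\otimes\R$;
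\item for each $v$ and each $G_i\in J$, a dominant weight $\omega_{i,v}$ which is nontrivial on $G_i$.
\end{itemize}
For all $(l,k')$ in the type, (a) holds with bounded factors, and $u=k'(n^+)^{-1}$ satisfies
\begin{equation}\label{eq:active}
\|(u^{-1}w)_\chi\|_v\ge C^{-1}\ \ (\chi\in\Sigma_v),\qquad \|(u^{-1}w_i)_{\omega_{i,v}}\|_v\ge C^{-1}.
\end{equation}

Given $(\gamma,q)$, choose Cartan decompositions $\gamma=ktl$ and $q=k't'l'$, and a type containing $(l,k')$. Let $f(\gamma,q)$ be the element $f$ of that type. Then
\[
\gamma fu=k\,(tn^-t^{-1})\,a\cdot t,\qquad u^{-1}q=t'\cdot(t'^{-1}n^+t')\,l' .
\]
Thus $(\gamma f,q)$ is $\Omega$--aligned with data $(u,t)$, for a fixed bounded set $\Omega$, and $\log t=\kappa(\gamma)$.

\emph{Step 3: comparing two factorizations.} Suppose that $\gamma_1*q_1=\gamma_2*q_2$. Put
\[
h=(\gamma_1f_1)^{-1}\gamma_2f_2=q_1q_2^{-1},\qquad b=\kappa(\gamma_1)-\kappa(\gamma_2).
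\]
By Lemma \ref{lem:diamond}, $h^{-1}$ is a bounded element times $t_2^{-1}t_1u_1^{-1}$. Together with \eqref{eq:active} this gives, for the weights belonging to the type of $(\gamma_1,q_1)$,
\begin{align}
\log\|h^{-1}w\|_v&\ge\chi(b_v)-C\qquad(\chi\in\Sigma_v),\label{eq:w}\\
\log\|h^{-1}w_i\|_v&\ge\omega_{i,v}(b_v)-C.\label{eq:wi}
\end{align}

To prove (1), suppose that $h\in H$ and that the two pairs have the same type. Then $hw=cw$ for some $c\in K^\times$. By \eqref{eq:w} we have $\chi(b_v)\le-\log|c|_v+C$. Exchanging the two pairs gives the opposite inequality, so
\[
\chi(b_v)=-\log|c|_v+O(1)\qquad\text{for all }\chi\in\Sigma_v .
\]
The differences of these weights span, so $b$ is bounded. By Lemma \ref{lem:diamond}, $h$ lies in a fixed bounded subset of $G_\V$, and hence in a fixed finite subset of $\Gamma$. The pair $(\gamma_2,q_2)$ is determined by $(\gamma_1,q_1)$ and $h$. As there are finitely many types, (1) follows.

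To prove (2), suppose that $h$ normalizes $H$. Then $h\in M$, so $hw_i=c_iw_i$ with $c_i\in K^\times$. For $v\notin\V$ the group $\Gamma$ is bounded in $G(K_v)$, so $|c_i|_v=1$. The product formula gives $\sum_{v\in\V}d_v\log|c_i|_v=0$. Summing \eqref{eq:wi} with the weights $d_v$, we obtain
\[
\sum_{v\in\V}d_v\,\omega_{i,v}(\kappa(\gamma_1)_v)\le\sum_{v\in\V}d_v\,\omega_{i,v}(\kappa(\gamma_2)_v)+C .
\]
A nonzero dominant weight of a simple group is positive on its closed Weyl chamber minus the origin. So the left side is at least $C^{-1}\|\kappa^{\{G_i\}}(\gamma_1)\|$, while the right side is at most $C(1+\|\kappa(\gamma_2)\|)$. Summing over $G_i\in J$ gives (2).
\end{proof}

The first property already suffices for a fixed subgroup.

\begin{proof}[Proof of Theorem \ref{th:sum}]
Let $r$ be the maximal length of an element of $F$, and fix $m$. The operation $*$ maps the disjoint union of the sets $S_{m-n}\times(H\cap B_n)$, for $0\le n\le m$, into $B_{m+r}$. It is at most $C_0$--to--one there, so
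\[
\sum_{n=0}^m\#S_{m-n}\,\#(H\cap B_n)\le C_0\,\#B_r\,\#B_m .
\]
By Lemma \ref{lem:growth} and submultiplicativity, $\#S_{m-n}\ge(1-\beta^{-1})\#B_m/\#B_n$. Hence the partial sums of the series are bounded.
\end{proof}

\section{Counting sets with almost disjoint translates}\label{sec:count}

The subvarieties in Theorem \ref{th:structure} may vary with the radius, and may be dense only along a sparse sequence of radii. The following theorem is designed for this situation.

\begin{theorem}\label{th:count}
Let $n_i\to\infty$, and let $A_i\subset B_{n_i}$ satisfy $\#A_i\ge\delta\,\#B_{n_i}$ for some $\delta>0$. Let $\Lambda\le\Gamma\times\Gamma$ be a subgroup such that
\begin{equation}\label{eq:null}
\frac{\#(A_i\cap hA_ih'^{-1})}{\#B_{n_i}}\to0\qquad\text{for every }(h,h')\in(\Gamma\times\Gamma)\setminus\Lambda .
\end{equation}
Then at least one of the groups
\[
N=\{h:(h,1)\in\Lambda\},\qquad N'=\{h':(1,h')\in\Lambda\}
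\]
is wide.
\end{theorem}

\begin{proof}
Suppose that neither is wide. Put $J=J(N)$ and $J'=J(N')$.

\emph{Step 1: constants.} For a small $\epsilon>0$ and $j\ge1$, let
\[
E_j=\{\gamma\in B_j:\|\kappa^J(\gamma)\|\ge\epsilon j\},\qquad E'_j=\{\gamma\in B_j:\|\kappa^{J'}(\gamma)\|\ge\epsilon j\}.
\]
The projection of $\kappa(N')$ to the factors outside $J'$ is bounded. So (C2) and (C3) show that every coset $bN'$ contains at most $Ce^{C\epsilon j}$ elements of $B_j\setminus E'_j$, where $C$ does not depend on $\epsilon$. The same holds for $N$ and $E_j$. Fix $\epsilon$ with $e^{C\epsilon}<\beta$, and then $j_0$ such that
\begin{equation}\label{eq:j0}
Ce^{C\epsilon j}\beta^{-j}\le\delta/4\qquad\text{for all }j\ge j_0 .
\end{equation}

Replacing each $A_i$ by $A_i^{-1}$ exchanges the two factors of $\Lambda$, and hence exchanges $N$ and $N'$. We may therefore assume that
\begin{equation}\label{eq:sym}
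\#E_j\ge\#E'_j
\end{equation}
for infinitely many $j$.

Apply Proposition \ref{prop:join} to $N$, and let $r$ be the maximal length of an element of $F$. Fix an integer
\begin{equation}\label{eq:m}
m>4C_0\,\#B_r/\delta .
\end{equation}
Choose $j_0<j_1<\dots<j_m$, with $j_1,\dots,j_m$ satisfying \eqref{eq:sym}, and increasing so fast that
\begin{equation}\label{eq:gap}
\epsilon j_{k+1}>C_0\,(1+\|\kappa(\gamma)\|)\qquad\text{for all }\gamma\in B_{j_k},\ 1\le k<m .
\end{equation}

Let $R=2j_m+2r$. Remove from $A_i$ its intersections with the finitely many sets $hA_ih'^{-1}$ for which $h,h'\in B_R$ and $(h,h')\notin\Lambda$. By \eqref{eq:null} we can fix $i$ so large that $n=n_i\geq j_m$ and the remaining set $A$ satisfies $\#A\ge\delta\,\#B_n/2$. By construction,
\begin{equation}\label{eq:exact}
g_1,g_2\in A,\quad h,h'\in B_R,\quad g_1=hg_2h'^{-1}\quad\Longrightarrow\quad(h,h')\in\Lambda .
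\end{equation}

\emph{Step 2: removing suffixes.} Let $j\in\{j_1,\dots,j_m\}$. For each $g\in A$, cut a geodesic word to write
\[
g=q(g)\,b(g),\qquad|q(g)|\le n-j,\qquad|b(g)|\le j .
\]
If $q(g_1)=q(g_2)$, then \eqref{eq:exact} shows that $b(g_1)^{-1}b(g_2)\in N'$. Hence the number of $g\in A$ with $b(g)\notin E'_j$ is at most
\[
Ce^{C\epsilon j}\,\#B_{n-j}\le Ce^{C\epsilon j}\beta^{-j}\,\#B_n\le\frac\delta4\,\#B_n ,
\]
by Lemma \ref{lem:growth} and \eqref{eq:j0}. So at least $\delta\,\#B_n/4$ elements $g\in A$ have $b(g)\in E'_j$. In particular $E'_j$ is nonempty, and so is $E_j$.

Partition $E'_j$ into its intersections with the cosets $bN'$. By the pigeonhole principle, some nonempty part $Y_j$ satisfies
\[
\frac{\#\{g\in A:b(g)\in Y_j\}}{\#Y_j}\ge\frac{\delta\,\#B_n}{4\,\#E'_j}.
\]
Let $Q_j=\{q(g):g\in A,\ b(g)\in Y_j\}$. Each element of $Q_j$ arises from at most $\#Y_j$ such elements $g$. Using \eqref{eq:sym}, we conclude that
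\begin{equation}\label{eq:Q}
\#E_j\cdot\#Q_j\ge\frac\delta4\,\#B_n .
\end{equation}

\emph{Step 3: attaching prefixes.} Set
\[
Z_j=\{\gamma*q:\gamma\in E_j,\ q\in Q_j\}\subset B_{n+r}.
\]
Let $j,j'\in\{j_1,\dots,j_m\}$, and suppose that
\[
\gamma_1*q_1=\gamma_2*q_2,\qquad(\gamma_1,q_1)\in E_j\times Q_j,\quad(\gamma_2,q_2)\in E_{j'}\times Q_{j'} .
\]
Choose $b_1\in Y_j$ and $b_2\in Y_{j'}$ such that $g_1=q_1b_1$ and $g_2=q_2b_2$ lie in $A$. The element $h=q_1q_2^{-1}=(\gamma_1f_1)^{-1}\gamma_2f_2$ has length at most $R$, and
\[
g_1=h\,g_2\,(b_1^{-1}b_2)^{-1}.
\]
By \eqref{eq:exact},
\begin{equation}\label{eq:inL}
(h,\,b_1^{-1}b_2)\in\Lambda .
\end{equation}

If $j=j'$, then $b_1^{-1}b_2\in N'$, and \eqref{eq:inL} gives $h\in N$. So in all the factorizations of a given element of $Z_j$, the second terms lie in one coset $Nq_0$. Proposition \ref{prop:join}(1) and \eqref{eq:Q} yield
\[
\#Z_j\ge\frac{\delta}{4C_0}\,\#B_n .
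\]

If $j>j'$, we use instead that $N\times\{1\}$ is normal in $\Lambda$. By \eqref{eq:inL}, $h$ normalizes $N$. Proposition \ref{prop:join}(2) then gives
\[
\epsilon j\le\|\kappa^J(\gamma_1)\|\le C_0\,(1+\|\kappa(\gamma_2)\|),
\]
which contradicts \eqref{eq:gap}. Thus $Z_{j_1},\dots,Z_{j_m}$ are pairwise disjoint, and
\[
\frac{m\delta}{4C_0}\,\#B_n\le\#B_{n+r}\le\#B_r\,\#B_n .
\]
This contradicts \eqref{eq:m}.
\end{proof}

\section{Generic elements and the action $\Gamma\curvearrowright X$}\label{sec:generic}

\subsection{Subvarieties}

To apply Theorem \ref{th:count}, we shrink a dense subvariety until its distinct translates are almost disjoint.

\begin{proof}[Proof of Theorem \ref{th:structure}]
Suppose that the theorem fails for some $D$ and $\epsilon$. Then there are $n_i\to\infty$ and subvarieties $V_i$, defined in degree at most $D$ and of density at least $\epsilon$ in $B_{n_i}$, none of which contains a coset as in the statement.

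Let $\W$ be the finite dimensional space of functions on $G(\C)$ given by polynomials of degree at most $D$. The group $G\times G$ acts on $G$ by $(h,h')\cdot g=hgh'^{-1}$, and hence acts linearly on $\W$.

Consider all ways of choosing a subsequence of indices, and subspaces $I_i\le\W$ of a common dimension, such that $I_i$ contains the equations of $V_i$ and the zero set $V_i'$ of $I_i$ has density bounded away from zero in $B_{n_i}$. Make such a choice with the largest possible dimension.

Since $\Gamma\times\Gamma$ is countable, we may pass to a further subsequence so that each of its elements either preserves $I_i$ for all large $i$, or preserves $I_i$ for only finitely many $i$. The elements of the first kind form a subgroup $\Lambda$. If $(h,h')\notin\Lambda$, then for large $i$ the space $I_i+(h,h')I_i$ is strictly larger than $I_i$, and its zero set is $V'_i\cap hV'_ih'^{-1}$. By maximality, the density of this set in $B_{n_i}$ tends to zero.

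Thus Theorem \ref{th:count} applies to $A_i=V'_i\cap B_{n_i}$, and one of $N$, $N'$ is wide. Suppose first that $N$ is wide. The linear span of $N\times\{1\}$ in $\mathrm{End}(\W)$ is spanned by finitely many of its elements, and for large $i$ all of these preserve $I_i$. For such $i$ the whole Zariski closure $\overline N\times\{1\}$ preserves $I_i$. So for any $x\in A_i$ we have $\overline Nx\subset V_i'\subset V_i$.

If $N'$ is wide, the same argument shows that $V_i$ contains $x\overline{N'}=(x\overline{N'}x^{-1})x$. In both cases we have a contradiction.
\end{proof}

\subsection{Genericity of loxodromics}

\begin{proof}[Proof of Theorem \ref{th:char}]
Each set $\{g\in G(\C):\det(t-g)=p(t)\}$ is defined by polynomials of degree at most $d$. By Lemma \ref{lem:charpoly} it contains no coset of a wide subgroup. So for every $\epsilon>0$, Theorem \ref{th:structure} shows that all these sets have density less than $\epsilon$ in $B_n$ once $n\ge n_0$.
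\end{proof}

\begin{proof}[Proof of Theorem \ref{th:lox}]
We return to the original field $K$. By the Cartan decomposition, the displacement $d_X(x,gx)$ is comparable to $\sum_{v\in\V}\log\|g\|_v$, up to additive and multiplicative constants. Applying this to the powers of $g$ shows that $\tau_X(g)$ is comparable to $\sum_{v\in\V}\log\rho_v(g)$, where $\rho_v(g)\ge1$ is the spectral radius of $g$ over $K_v$.

If $\tau_X(g)\le L$, the coefficients of the characteristic polynomial of $g$ are therefore $\V$--integers which are bounded, in terms of $L$, at every $v\in\V$. There are only finitely many such polynomials. By Theorem \ref{th:char},
\[
\frac{\#\{g\in B_n:\tau_X(g)\le L\}}{\#B_n}\to0
\]
as $n\to\infty$.
\end{proof}

\end{document}
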